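# Optimal radii of stability for local zeta functions, and the gaps between critical exponents

Claude

*Autonomous unpublished manuscript*

## Abstract

The finiteness of $\int|f|^{-\delta}dV$ is known to survive small holomorphic deformations of $f$. We determine how small they have to be. If $|f|\le1$ and the integral equals $A$, then it stays finite, polynomially bounded and Hölder continuous on a ball of radius $cA^{-1/(\delta-\delta_-)}$ around $f$. Here $\delta_-$ is the largest critical exponent below $\delta$ that occurs in the given dimension. The power is optimal, and no constant depends on $f$. The only exceptions are the countably many $\delta$ which are themselves critical exponents. For these we obtain the radius $e^{-CA}$, and no power of $A$ is admissible. In dimensions 1 and 2 the integral grows by at most a bounded factor on the ball of optimal radius. In higher dimensions the same is proved for the gaps between thresholds of log terminal singularities.

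## 1. Introduction

This paper deals with the local zeta functions

$$(1.1)\qquad \int_{B_r}|f(z)|^{-\delta}\,dV,$$

where $B_r\subset\mathbb C^n$ is the polydisk of radius $r$, and $f$ is a $J$-vector of holomorphic functions on $B=B_1$. We write $\|f\|=\sup_B|f|$. The question is how far $f$ can be moved before (1.1) diverges.

That it can be moved a little is well understood. Tian [22] proved this for $n=2$. The Main Theorem of Phong and Sturm [21], which builds on a lemma of Siu, states that in any dimension (1.1) is finite and continuous along a holomorphic one-parameter deformation, once the polydisks are shrunk. Demailly and Kollár [10] proved continuity under all small deformations, including plurisubharmonic ones. Hiep [14] found a short proof and a weighted version, and Darvas and Zhang [7] have treated klt pairs. In these statements the size of the admissible deformations depends on $f$ in an unspecified way. Effective results are known for a change of the exponent: if $\|f\|\le1$ and the integral over $B$ equals $A$, then $\delta$ can be increased by an amount of order $1/A$ (Berndtsson [1], Guan and Zhou [12]).

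The answer to our question depends on the arithmetic of $\delta$. The *critical exponent* $\delta_0(h)$ of a germ $h$ at $0$ is the supremum of those $s$ for which $|h|^{-s}$ is integrable near $0$. It is twice the log canonical threshold, and when it is finite, $|h|^{-\delta_0(h)}$ is not integrable. Let $\mathcal E_n\subset\mathbb Q\cap[0,2n]$ be the set of critical exponents of polynomial maps on $\mathbb C^n$ vanishing at $0$, with any number of components. This set is closed [9], [17], and contains no infinite strictly increasing sequence [8]. Each positive $\delta\notin\mathcal E_n$ therefore lies in a gap

$$\delta_-<\delta<\delta_+,\qquad \delta_-\in\mathcal E_n,\qquad \delta_+\in\mathcal E_n\cup\{\infty\},\qquad(\delta_-,\delta_+)\cap\mathcal E_n=\emptyset .$$

For example, the positive elements of $\mathcal E_1$ are the numbers $2/k$, and $(5/3,2)$ is a gap of $\mathcal E_2$.

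We also need the set $\mathcal E_n^*$ of doubled log canonical thresholds of nonzero ideals at points of $n$-dimensional klt varieties. By the ascending chain condition of [13], all but countably many $\delta>0$ lie in an interval $(\tau,\tau')$ with

$$(1.2)\qquad \tau\in\mathcal E_n^*,\qquad(\tau,\tau')\cap\mathcal E_n^*=\emptyset .$$

For $n\le2$, klt singularities are quotient singularities, so $\mathcal E_n^*=\mathcal E_n\setminus\{0\}$ by [8].

MAIN THEOREM. *Fix $n$, $J$, $0<r<1$, $\delta>0$ and $\kappa\ge0$. Let $f$ be a $J$-vector of holomorphic functions on $B$ with $\|f\|\le1$ and $A=\int_B|f|^{-\delta}dV<\infty$. The constants $c,C,\theta$ below depend only on $n,J,r,\delta,\kappa$.*

(i) *Assume that $\delta\notin\mathcal E_n$ and $\delta+\kappa<\delta_+$. Then every holomorphic $g$ in the ball*

$$(1.3)\qquad \|g-f\|\le c\,A^{-1/(\delta-\delta_-)}$$

*satisfies*

$$(1.4)\qquad \int_{B_r}|g|^{-\delta-\kappa}dV\le CA^{\theta}.$$

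*If $0<\kappa\le1$, any two elements $g,h$ of this ball satisfy*

$$(1.5)\qquad \int_{B_r}\big|\,|g|^{-\delta}-|h|^{-\delta}\big|\,dV\le CA^\theta\,\|g-h\|^\kappa .$$

(ii) *Assume that $\delta$ and $\delta+\kappa$ lie in an interval $(\tau,\tau')$ satisfying* (1.2). *Then* (1.4) *and* (1.5) *hold on the ball $\|g-f\|\le cA^{-1/(\delta-\tau)}$ with*

$$\theta=1+\frac{\kappa}{\delta-\tau}.$$

*In particular $\int_{B_r}|g|^{-\delta}dV\le CA$ there. For $n\le2$ this applies with $(\tau,\tau')=(\delta_-,\delta_+)$.*

(iii) *For every $\delta>0$, the functional $g\mapsto\int_{B_r}|g|^{-\delta}dV$ is continuous and at most $CA$ on the ball $\|g-f\|\le e^{-CA}$.*

If $g(z,w)$ is holomorphic and bounded by 1 on a unit polydisk, the Schwarz lemma gives $\|g(\cdot,w)-g(\cdot,0)\|\le2\max|w_i|$. Thus the theorem contains that of Phong and Sturm, with the radius of the parameter disk expressed through the value of the integral at the center.

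We show in Section 7 that the power in (1.3) cannot be lowered, that (1.5) fails for $\kappa>\delta_+-\delta$, and that no power of $A$ can serve as a radius when $\delta\in\mathcal E_n$. For $n\le2$, the radius (1.3) and the bound (1.4) given by (ii) are optimal up to constant factors. Two consequences are a Łojasiewicz inequality for (1.1), and a description of the exponents for which $|f|^{-1}$ obeys a reverse Hölder inequality (Corollaries 4.2 and 7.1).

One point remains open. Ideally (i) would hold with $\theta=1+\kappa/(\delta-\delta_-)$ in every dimension. We prove this whenever (1.2) holds with $\tau=\delta_-$ and $\tau'>\delta+\kappa$. In the remaining cases, which require $n\ge3$, we have neither a proof nor a counterexample, and we do not compute $\theta$.

The analytic input is a variant of Hiep's extension argument, given in Section 2. In Section 3 we write (1.1) as an average of integrals of Taylor polynomials of a fixed degree. This refines the truncation method of [10], and loses nothing in the exponents. In the spirit of the algebraic estimates of [21], we then replace volumes by semialgebraic functions of nearly the same size. Part (i) follows in Section 4. For part (ii), one-parameter degenerations are analyzed in Section 5 with the minimal model program, and the result is made uniform in Section 6.

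## 2. Estimates from the extension theorem

We use the following conventions.

- The letters $c$ and $C$ denote positive constants, and $X\sim Y$ means $cY\le X\le CY$.
- We set $|f|_\epsilon=\max(|f|,\epsilon)$. If $\|g-f\|\le\epsilon$, then $|g|_\epsilon\ge\frac12|f|_\epsilon$.
- $D$ is the unit disk in $\mathbb C$. Note also that $A\ge\pi^n$, since $\|f\|\le1$.

We need the following case of the Ohsawa–Takegoshi theorem with weights [11, Theorem 2.2].

GUAN–ZHOU THEOREM. *Let $\phi$ be plurisubharmonic on $B\times D$, and let $w_0\in D$ satisfy $I=\int_Be^{-\phi(z,w_0)}dV<\infty$. Let $\chi>0$ be smooth on $(0,\infty)$, with $\chi(x)e^{-x}$ decreasing and integrable. Then there is a holomorphic function $F$ on $B\times D$ with $F(z,w_0)=1$ and*

$$(2.1)\qquad \int_{B\times D}\chi\Big(\log\frac{4}{|w-w_0|^2}\Big)|F|^2e^{-\phi}\le CI\int_0^\infty\chi(x)e^{-x}dx,$$

*where $C$ is an absolute constant.*

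The next lemma is closely related to the lower bounds for volumes of sublevel sets in [12]. The device of extending the constant 1 from a hyperplane near the origin is taken from [14].

LEMMA 2.1. *Let $\tau,\gamma>0$, $0<r<1$ and $R\ge1$. There are constants $c_0,C$ such that, if $\|h\|\le R$, $0<\epsilon<1$, and*

$$m:=\epsilon^\gamma\int_B|h|_\epsilon^{-\tau-\gamma}dV\le c_0,$$

*then*

$$\int_{B_r\cap\{|h|<\epsilon\}}|h|^{-\tau}dV\le C\,m\log(e/\epsilon).$$

*Proof.* Set $w_0=\epsilon^{\gamma/2}$, $T=\log(1/w_0^2)$, $b=1/(1+T)$, and apply (2.1) with

$$\phi=(\tau+\gamma)\log\max(|h(z)|,|w|^{2/\gamma}),\qquad\chi(x)=1+be^{(1-b)x}.$$

Then $I=m/w_0^2$ and $\int_0^\infty\chi e^{-x}dx=2$. Since $I\ge\pi^nR^{-\tau-\gamma}$, we have $w_0\le1/2$ for small $c_0$.

As $\chi\ge1$ and $\phi\le C$, we get $\|F\|_{L^2}^2\le CI$. Hence $|\partial_wF|\le C\sqrt I$ for $z\in B_r$, $|w|\le1/2$. For $|w|\le w_0$ it follows that $|F-1|\le Cw_0\sqrt I=C\sqrt m\le1/2$.

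For the same $w$, the weight in (2.1) is at least $\chi(T)\ge e^{T-1}/(1+T)$. Since $I=e^Tm$, we obtain

$$\int_{B_r}\int_{|w|<w_0}e^{-\phi}\le C(1+T)\,m .$$

If $|h(z)|<\epsilon$, the disk $|w|<|h(z)|^{\gamma/2}$ contributes $\pi|h(z)|^{-\tau}$ to the inner integral. The lemma follows. ∎

LEMMA 2.2. *Let $0<\tau<\delta$, and let $f$ and $A$ be as in the Main Theorem. If $\|g-f\|\le\epsilon=cA^{-1/(\delta-\tau)}$ with $c$ small enough, then $\int_{B_r}|g|^{-\tau}dV\le CA$.*

*Proof.* Take $\gamma=\delta-\tau$ and $h=g$ in Lemma 2.1. Then $m\le2^\delta\epsilon^{\gamma}A=2^\delta c^\gamma$, so the region $|g|<\epsilon$ contributes at most $C\log(e/\epsilon)\le CA$. Elsewhere $|g|\ge|f|/2$. ∎

*Proof of the Main Theorem, part* (iii). Let $m(T)=e^{-T}\int_B|f|_{e^{-T}}^{-\delta-1}dV$. By Fubini's theorem,

$$\int_0^\infty m(T)\,dT\le(1+1/\delta)A .$$

So $m(T)\le2^{-\delta-1}c_0$ for some $0<T\le C_1A$, where $c_0$ corresponds to $\tau=\delta$, $\gamma=1$, $R=2$.

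If $\|g-f\|\le e^{-C_1A}$, then Lemma 2.1 applies to $g$ with $\epsilon=e^{-T}$. It gives $\int_{B_r}|g|^{-\delta}dV\le2^\delta A+C(1+T)\le CA$. We may do this with a slightly larger $r$. Continuity at each such $g$ then follows from [10, Theorem 0.2]. ∎

## 3. Algebraic estimates for volumes

A. *Semialgebraic sizes.* We use freely the Tarski–Seidenberg theorem, the curve selection lemma, and the Puiseux expansion of semialgebraic and subanalytic functions of one variable [2], [4]. An *arc* in a set $U$ is a real-analytic map on an interval $[0,t_0)$ which takes values in $U$ for $t>0$. Constants in estimates along an arc may depend on the arc.

Let $X\subset U\times[-1,1]^d$ be semialgebraic, and let $V(u)$ be the volume of its fiber over $u\in U$.

LEMMA 3.1. *There is a semialgebraic function $\nu\ge0$ on $U$ such that, for every $0<\eta<1$,*

$$(3.1)\qquad \nu\le V\le C_\eta\,\nu^{1-\eta}.$$

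*Along an arc, $V\ge ct^p$ implies $\nu\ge c't^p$.*

*Proof.* Let $\nu_d$ be the characteristic function of $X$, and define successively

$$\nu_{k-1}(u,x_1,\dots,x_{k-1})=\sup_{y>0}\ y\cdot\mathrm{length}\{x_k\in[-1,1];\ \nu_k>y\}.$$

The sets on the right consist of boundedly many intervals with semialgebraic endpoints, so each $\nu_k$ is semialgebraic. Chebychev's inequality gives $\nu_{k-1}\le\int\nu_k\,dx_k$. On the other hand,

$$\int\nu_k^{1-\eta}dx_k\le\int_0^\infty y^{-\eta}\min(2,\nu_{k-1}/y)\,dy\le C_\eta\,\nu_{k-1}^{1-\eta}.$$

Iterating both inequalities gives (3.1) with $\nu=\nu_0$.

Along an arc with $V\ge ct^p$, we have $\nu\sim t^q$ for some $q$. By (3.1), $q(1-\eta)\le p$ for all $\eta$, so $q\le p$. ∎

To remove the loss in (3.1) later on, we need curve selection for $V$ itself.

LEMMA 3.2. *Assume that $U$ is bounded, and let $\omega>0$ be semialgebraic on $U$. If $V/\omega$ is bounded near $t=0$ along every arc in $U$, then it is bounded on $U$.*

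*Proof.* By the theorem of Comte, Lion and Rolin [6], $V$ is a polynomial in finitely many positive globally subanalytic functions $v_j$ and their logarithms. By the rectilinearization theorem (see [2], [20]), $U$ is a finite union of images $\psi((0,1)^k)$ with the following properties. The map $\psi$ is analytic near $[0,1]^k$, and each of $\omega\circ\psi$, $v_j\circ\psi$ is a Laurent monomial times a positive analytic function on $[0,1]^k$. Thus

$$(V/\omega)\circ\psi=\sum_I\varphi_I(x)\prod_i(\log x_i)^{I_i},$$

where the sum is finite and each $\varphi_I$ is analytic up to a monomial denominator.

By hypothesis, the sum is bounded as $x_i\to0$ with the other variables fixed. The monomials in the logarithms are linearly independent over the meromorphic functions. Hence each $\varphi_I$ has no pole along $x_i=0$, and vanishes there if $I_i>0$. This holds for every $i$, so each term is bounded. ∎

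B. *Reduction to polynomials.* Fix an integer $M$. Let $\mathcal P$ be the space of $J$-vectors of polynomials of degree less than $M$ in $\zeta\in\mathbb C^n$, with a norm $|P|$ on the coefficients. Set

$$\hat P=(P,\zeta_1^M,\dots,\zeta_n^M),\qquad V(P,\alpha)=\mathrm{Vol}\{\zeta\in B;\ |\hat P(\zeta)|<\alpha\},$$

and let $\nu(P,\alpha)$ be given by Lemma 3.1. We only consider $P$ in a fixed ball $|P|\le R$. Then $\nu(P,\alpha)\ge c$ for $\alpha\ge C$.

Let $r<r'\le1$ and $\varrho=(r'-r)/4$. For $\|g\|\le3$ and $q\in B_{r+\varrho}$, let $P_q\in\mathcal P$ be the Taylor polynomial at $\zeta=0$ of $g(q+\varrho\zeta)$. By the Cauchy estimates, $|P_q|\le R$ for a suitable $R$, and

$$(3.2)\qquad |\hat P_q(\zeta)|\sim|g(q+\varrho\zeta)|+|\zeta|^M,\qquad\zeta\in B .$$

LEMMA 3.3. *Let $s>0$, $\sigma=s+2n/M$ and $0<\epsilon\le1$. Then*

$$(3.3)\qquad \int_{B_r}|g|^{-s}\le C\int_{B_{r+\varrho}}\int_B|\hat P_q(\zeta)|^{-\sigma},\qquad\int_{B_{r+\varrho}}\int_B|\hat P_q(\zeta)|_\epsilon^{-\sigma}\le C\int_B|g|_\epsilon^{-s},$$

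*where the double integrals are taken in $q$ and $\zeta$.*

*Proof.* Use (3.2), replace the variable $q$ by $z=q+\varrho\zeta$, and integrate first in $\zeta$. The new domain lies between $B_r\times B$ and $B\times B$. It remains to note that $\int_B(y+|\zeta|^M)^{-\sigma}dV\sim y^{-s}$ for $0<y\le3$. ∎

## 4. Stability between consecutive critical exponents

In this section $(\delta_-,\delta_+)$ is a gap of $\mathcal E_n$. Let $\Sigma=\{P\in\mathcal P;\ \delta_0(\hat P)\le\delta_-\}$, and let $d(P)=\min(1,\mathrm{dist}(P,\Sigma))$.

LEMMA 4.1. *For $0<\sigma<\delta_+$ there are $C,L$ such that $\int_B|\hat P|^{-\sigma}dV\le C\,d(P)^{-L}$ whenever $|P|\le R$.*

*Proof.* Choose a rational $\sigma_1>\sigma$ in the gap, and set $N(P)=\sup_{\alpha>0}\alpha^{-\sigma_1}\nu(P,\alpha)$. By (3.1), and because $N\ge c$ on bounded sets,

$$(4.1)\qquad N(P)\le\int_B|\hat P|^{-\sigma_1}dV,\qquad\int_B|\hat P|^{-s}dV\le C_sN(P)\quad(s<\sigma_1).$$

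If $P\in\Sigma$, the second inequality shows that $N(P)=\infty$.

If $P\notin\Sigma$, then $\delta_0(\hat P)\ge\delta_+$. Since $\hat P$ can vanish only at $0$, the function $|\hat P|^{-\sigma_2}$ is integrable on $B$ for some $\sigma_2>\sigma_1$. Apply Lemma 2.2 on $B_{1/2}$ to a constant multiple of $\hat P$, and use $|\hat P|\ge2^{-M}$ elsewhere. It follows that $N$ is bounded near $P$.

Thus $\Sigma=\{N=\infty\}$ is closed and semialgebraic, and $N$ is locally bounded on its complement. The function

$$x\longmapsto\sup\{N(P);\ |P|\le R,\ d(P)\ge x\}$$

is therefore finite and semialgebraic, so it is at most $Cx^{-L}$. Now use (4.1). ∎

THEOREM 1. *Let $r<r'<1$ and $0<s<\delta_+$. There are constants $C,L$ with the following property. Let $\|g\|\le2$ and $0<d\le1$, and assume that $|h|^{-\delta_-}$ is integrable on $B_{r'}$ for every holomorphic $h$ with $\|h-g\|\le d$. Then*

$$\int_{B_r}|g|^{-s}dV\le Cd^{-L}.$$

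*Proof.* Choose $M$ so that $\sigma=s+2n/M<\delta_+$. Let $q\in B_{r+\varrho}$, and let $Q\in\mathcal P$ satisfy $|Q|\le cd$. For small $c$, the map $h(z)=g(z)+Q((z-q)/\varrho)$ lies within distance $d$ of $g$. Its Taylor polynomial at $q$ is $P_q+Q$.

By (3.2) applied to $h$, the power $-\delta_-$ of $|\widehat{P_q+Q}|$ is integrable near $0$. So $P_q+Q\notin\Sigma$. Hence $d(P_q)\ge cd$, and the theorem follows from Lemma 4.1 and (3.3). ∎

*Proof of the Main Theorem, part* (i). Fix $r'\in(r,1)$. By Lemma 2.2 with $\tau=\delta_-$, the function $|h|^{-\delta_-}$ is integrable on $B_{r'}$ whenever $\|h-f\|\le2d$, where $d=cA^{-1/(\delta-\delta_-)}$. So Theorem 1 applies to every $g$ with $\|g-f\|\le d$, and gives (1.4).

For $0<\kappa\le1$ and $x,y>0$,

$$(4.2)\qquad |x^{-\delta}-y^{-\delta}|\le C|x-y|^\kappa\,(x^{-\delta-\kappa}+y^{-\delta-\kappa}).$$

Thus (1.4) implies (1.5). ∎

COROLLARY 4.2. *Let $\delta\notin\mathcal E_n$, $r<r'<1$ and $\|f\|\le1$. Let $d(f)$ be the distance in the sup norm from $f$ to the set of holomorphic $h$ with $\int_{B_{r'}}|h|^{-\delta}dV=\infty$. Then, with constants independent of $f$,*

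$$\int_B|f|^{-\delta}dV\ge c\,d(f)^{-(\delta-\delta_-)},\qquad\int_{B_r}|f|^{-\delta}dV\le C\,d(f)^{-L}.$$

*Proof.* The first inequality follows from part (i) on $B_{r'}$. The second is Theorem 1 with $d=d(f)/2$. ∎

## 5. Degenerations in one parameter

In this section and the next, $(\tau,\tau')$ satisfies (1.2). In this section $\sigma\in(\tau,\tau')$ is rational.

A. *Sizes of integrals.* Let $\mathcal X=\mathbb C^{n+1}$, with coordinates $(\zeta,t)$, and let $X_0=\{t=0\}$. Let $\mathfrak a$ be a polynomial ideal whose only zero is the origin. Write $|\mathfrak a|$ for the length of a vector of generators.

Take a projective log resolution $\pi:Y\to\mathcal X$ of $\mathfrak a$ and $X_0$ which is an isomorphism outside the origin. Let $E_0$ be the strict transform of $X_0$, and let $E_1,E_2,\dots$ be the exceptional divisors. Set

$$a_i=\mathrm{ord}_{E_i}\mathfrak a,\qquad b_i=\mathrm{ord}_{E_i}t,\qquad\ell_i=\mathrm{ord}_{E_i}(K_{Y/\mathcal X})+1-b_i,\qquad\lambda=\min_i\frac{2\ell_i-\sigma a_i}{b_i}.$$

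Then $a_0=\ell_0=0$, while $a_i,\ell_i>0$ for $i\ge1$. We call $E_i$ *minimizing* if it attains $\lambda$.

The following computation is standard (compare [5]).

LEMMA 5.1. *For small $t>0$,*

$$(5.1)\qquad \int_B|\mathfrak a(\zeta,t)|^{-\sigma}dV\le Ct^\lambda\log^n(1/t).$$

*The logarithm can be omitted if only one divisor is minimizing. Moreover, for each $i$,*

$$(5.2)\qquad \mathrm{Vol}\{\zeta\in B;\ |\mathfrak a(\zeta,t)|\le Ct^{a_i/b_i}\}\ge c\,t^{2\ell_i/b_i}.$$

*Proof.* Cover $\pi^{-1}(\overline B\times\{0\})$ by finitely many charts $|y_i|<1$ in which, after relabeling, $t=y_0^{b_0}\cdots y_p^{b_p}$ and $|\mathfrak a|\sim\prod_{i\le p}|y_i|^{a_i}$. Up to a unit, the form $d\zeta$ on a fiber of $t$ is

$$\prod_{i\le p}y_i^{\ell_i}\cdot\frac{dy_1}{y_1}\wedge\cdots\wedge\frac{dy_p}{y_p}\wedge dy_{p+1}\wedge\cdots\wedge dy_n .$$

With respect to the logarithmic measure, the integrand of (5.1) is thus of size $t^\lambda\prod_{i\le p}|y_i|^{2\ell_i-\sigma a_i-\lambda b_i}$. The exponents are nonnegative, and vanish only for minimizing divisors. Since $|y_i|\ge t$ for $i\le p$, we obtain (5.1).

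If only one divisor is minimizing, label it by $y_0$ whenever it meets the chart. The integrals in $y_1,\dots,y_p$ then converge. Finally, (5.2) comes from a chart with $p=0$ at a general point of $E_i$. ∎

B. *Minimizing divisors.* The main geometric fact is the following.

THEOREM 2. *Every minimizing divisor $E_i$ satisfies $2\ell_i\le\tau a_i$. If equality holds and $i\ge1$, then $E_i$ is the only minimizing divisor.*

We use the terminology of [18]. The minimal model program has been applied to weight functions of this kind in [19]. We need three results.

- *Minimal models* [3, Corollary 1.4.2]. For a $\mathbb Q$-factorial klt pair which is projective and birational over $\mathcal X$, the program with scaling over $\mathcal X$ exists and terminates. This applies to the dlt pairs below. Indeed, subtracting a small multiple of the pull-back of $X_0$ makes them klt, and changes no intersection number over $\mathcal X$.
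- *Negativity* [18, Lemma 3.39]. An exceptional $\mathbb Q$-Cartier divisor which is nef over $\mathcal X$ has nonpositive coefficients. Each fiber is contained in its support or disjoint from it.
- *Inversion of adjunction* [15]. A pair with a reduced divisor $S$ in its boundary is log canonical (lc) near $S$ if and only if the pair induced on the normalization of $S$ is lc.

Fix an integer $N>\sigma/2$. Let $H_1,\dots,H_N$ be the divisors of general linear combinations of the generators of $\mathfrak a$. Put $H=\frac1N\sum H_k$ and $\Delta=\sum_{i\ge0}E_i$. The same letters denote strict transforms on any model $\mu:W\to\mathcal X$ obtained from $Y$ by steps of the program. For $0\le x\le\sigma/2$, the pair $(Y,\Delta+xH)$ is dlt. On each $W$,

$$(5.3)\qquad K_W+\Delta+xH=\mu^*(K_{\mathcal X}+X_0+xH)+D_x,\qquad D_x=\sum(\ell_i-xa_i)E_i,$$

where the sum runs over the divisors present on $W$. The divisor $D_x$ is exceptional.

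LEMMA 5.2. *Let $x>0$ and $p\in\{1,2\}$. Assume that $(W,\Delta+xH)$ is lc, and that $E_i$ is an lc place of it with $\mathrm{ord}_{E_i}H>0$, computed on $W$. If the center of $E_i$ on $W$ lies in $p$ components of $\Delta$, then $2x\in\mathcal E^*_{n+1-p}$.*

*Proof of Lemma* 5.2. On $W$, all the $H_k$ differ from their total transforms by the same exceptional divisor. So $\mathrm{ord}_{E_i}H_k$ is independent of $k$.

Near a point of the center, take index one covers on which $K_W+\Delta$ and the $H_k$ become Cartier. These covers are étale in codimension one, so they preserve log canonicity and lc places [18, 5.19, 5.20]. Let $\mathfrak b$ be the ideal generated by the equations of the $H_k$ on the cover. Every valuation satisfies $v(\mathfrak b)\le v(H)$, with equality above $E_i$. Thus $x$ is the threshold of $\mathfrak b$ at a point, with respect to an lc pair whose log canonical divisor is Cartier.

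Suppose that the point lies on a part $S$ of the boundary. By inversion of adjunction, $x$ is also the threshold of the restricted ideal at some point above it on the normalization of $S$. The new pair is lc and has a Cartier log canonical divisor, so its boundary is again reduced. If $p=2$, take for $S$ the preimage of the first component. The new boundary contains the pull-back of the second, so it passes through the new point, and the step can be repeated. In either case the dimension has dropped by $p$.

Now pass to a dlt modification [16, Theorem 1.34], and choose a point where the threshold is attained. If it lies on the boundary, apply adjunction again and start over. Otherwise the variety is klt there, with empty boundary. Dimension zero cannot occur, since $x>0$ and $\mathfrak b$ vanishes at the point; in particular the case $n+1-p=0$ does not arise. A product with an affine space restores the dimension $n+1-p$. ∎

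*Proof of Theorem* 2. Let $E=E_i$ be minimizing, and write $a,b,\ell$ for its invariants. We may assume that $i\ge1$.

*The inequality.* Put $x_0=\sigma/2$, and run the program for $K_Y+\Delta+x_0H$ over $\mathcal X$. This divisor is numerically equivalent over $\mathcal X$ to $D_{x_0}-\frac\lambda2\pi^*X_0$, which is effective and does not contain $E$. Hence $E$ survives on the resulting model $W_0$, as a component of $\Delta$.

Next run the program for $K+\Delta$ with scaling of $H$. We obtain models $W_0,\dots,W_m$ and numbers

$$x_0\ge x_1\ge\dots\ge x_m\ge x_{m+1}=0 .$$

On $W_j$, the pair with boundary $\Delta+xH$ is lc and $K+\Delta+xH$ is nef, for $x_{j+1}\le x\le x_j$. The map from $W_j$ to $W_{j+1}$ is crepant for $\Delta+x_{j+1}H$. Set $W_{m+1}=W_m$.

Let $j$ be the largest index for which $E$ is an lc place of $(W_j,\Delta+x_jH)$. By (5.3) and negativity,

$$(5.4)\qquad \ell-x_ja=\mathrm{ord}_E\,D_{x_j}\le0,$$

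with $D_{x_j}$ taken on $W_j$. Since $\ell>0$, we have $x_j>0$ and $j\le m$. By maximality, $E$ is not an lc place of $(W_j,\Delta+x_{j+1}H)$. So $\mathrm{ord}_EH>0$ on $W_j$.

The center of $E$ lies in $\Delta$, and Lemma 5.2 gives $2x_j\in\mathcal E_n^*$. Since $2x_j\le\sigma<\tau'$, we get $2x_j\le\tau$. The inequality now follows from (5.4).

*The case of equality.* Put $x=\tau/2$ and assume that $\ell=xa$. Then $x_j=x$ and $\mathrm{ord}_ED_x=0$ on $W_j$. By the second part of the negativity lemma, $D_x=0$ there. So $(\mathcal X,X_0+xH)$ is lc, and $\ell_k\ge xa_k$ for all $k$.

Put $\rho=a/b$. By the inequality already proved, the minimizing divisors are exactly those with $\ell_k=xa_k$ and $a_k=\rho b_k$. Any other divisor with $\ell_k=xa_k$ has $a_k<\rho b_k$. Hence, for small rational $\eta>0$, the numbers

$$e_k=\ell_k-xa_k+\eta(\rho b_k-a_k)$$

are nonnegative, and vanish exactly for the minimizing divisors.

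We extract one minimizing divisor by the usual construction of a plt blow-up (see [23]). Let $\Gamma=(1-\eta\rho)E_0+\sum_{k\ge1}E_k$. The divisor $K_Y+\Gamma+(x+\eta)H$ is numerically equivalent over $\mathcal X$ to $\sum_{k\ge1}e_kE_k$. Its program therefore contracts exactly the exceptional divisors which are not minimizing.

Continue with the program for $K+\Gamma$, which is equivalent to $\sum_{k\ge1}(\ell_k+\eta\rho b_k)E_k$. This contracts all the remaining ones and, since $\mathcal X$ is smooth, ends at $\mathcal X$. Its last step $W\to\mathcal X$ has a single exceptional divisor $E'$. This divisor is minimizing, and $(W,E')$ is plt. By (5.3), the pair $(W,E'+E_0+xH)$ is crepant to $(\mathcal X,X_0+xH)$.

Suppose that $E''\ne E'$ is also minimizing, and let $v$ be its valuation. It is an lc place of the last pair, with center in $E'$. Its log discrepancy for the plt pair $(W,E')$ is therefore $v(E_0)+x\,v(H)$, and this number is positive. Both $E'$ and $E''$ have $a_k/b_k=\rho$, so $v(H)=\rho\,v(E_0)$ on $W$. Hence $v(H)>0$ and $v(E_0)>0$.

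Lemma 5.2 with $p=2$ now gives $\tau\in\mathcal E^*_{n-1}$. Adding a new variable $w$ and a new generator $w^k$ shows that $\tau+2/k\in\mathcal E_n^*$ for all $k$. This contradicts (1.2). ∎

C. *Estimates along arcs.* We return to the notation of Section 3.B.

LEMMA 5.3. *Let $(P_t,\beta_t)$ be an arc with $|P_t|\le R$ and $\beta_t\sim t^k$, $k\ge1$. There is a rational $u\in[0,k]$ such that, for every sufficiently large constant $K$, the level $\alpha_t=Kt^u$ satisfies*

$$(5.5)\qquad \nu(P_t,\alpha_t)\ge c\,t^{\tau u},$$

$$(5.6)\qquad \beta_t^{-\sigma}V(P_t,\beta_t)\le C\log^n(1/t)\ \alpha_t^{-\sigma}\nu(P_t,\alpha_t).$$

*If $u>0$ and $\nu(P_t,\alpha_t)\le Ct^{\tau u}$, the logarithm can be omitted.*

*Proof.* If $P_0(0)\ne0$, then $V(P_t,\beta_t)=0$ for small $t$, and we take $u=0$.

Otherwise, truncate the power series of $P_t$ in $t$ at order $k$, and let $\mathfrak a$ be generated by the components of the truncated $\hat P_t$ and by $t^k$. Then $|\mathfrak a|\sim|\hat P_t|+t^k$ on $B$. Let $E_i$ be minimizing, and set $u=a_i/b_i\le k$ and $l=\ell_i/b_i$.

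By (5.2) and Lemma 3.1, $\nu(P_t,\alpha_t)\ge ct^{2l}$. Theorem 2 gives $2l\le\tau u$, and (5.5) follows. The left side of (5.6) is at most a constant times the integral in (5.1), and $\lambda=2l-\sigma u$. This proves (5.6).

Under the last assumption we have $2l=\tau u$ and $i\ge1$. So $E_i$ is the only minimizing divisor, and Lemma 5.1 removes the logarithm. ∎

## 6. Stability with optimal bounds

We first make Lemma 5.3 uniform. Set

$$N_\sigma(P,\epsilon)=\sup_{\alpha\ge\epsilon}\alpha^{-\sigma}\nu(P,\alpha).$$

For rational $\sigma$, $|P|\le R$ and $\epsilon\le1$, this is a semialgebraic function bounded below by a positive constant.

THEOREM 3. *Let $\sigma\in(\tau,\tau')$ and $\gamma>0$ be rational. There are constants $c_1,C$ with the following property. Assume that $|P|\le R$, $0<\epsilon\le1$, and*

$$(6.1)\qquad \nu(P,\alpha)\le c_1\,\alpha^\tau(\alpha/\epsilon)^\gamma\quad\text{for all }\alpha\ge\epsilon .$$

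*Then $V(P,\beta)\le C\beta^\sigma N_\sigma(P,\epsilon)$ for all $\beta\le\epsilon$.*

*Proof.* Fix rational numbers $\sigma<\sigma_1<\sigma_2<\tau'$.

*Step* 1. We claim that, for $c_1$ small enough, (6.1) implies

$$(6.2)\qquad \beta^{-\sigma_1}\nu(P,\beta)\le N_{\sigma_1}(P,\epsilon)\quad\text{for all }\beta\le\epsilon .$$

If not, semialgebraic curve selection gives an arc of counterexamples $(c_{1,t},P_t,\epsilon_t,\beta_t)$ with $c_{1,t}\sim t^e$, $\epsilon_t\sim t^p$, $\beta_t\sim t^k$, where $e>0$ and $k\ge p$. Taking for $\alpha$ a large constant in (6.1) shows that $p>0$. By (3.1) with $\eta$ small,

$$(6.3)\qquad V(P_t,\alpha)\le Ct^{e/2}\alpha^\tau(\alpha/\epsilon_t)^\gamma,\qquad\alpha\ge\epsilon_t .$$

Integrating (6.3) gives $\epsilon_t^{\gamma+1}\int_B|\hat P_t|_{\epsilon_t}^{-\tau-\gamma-1}dV\le Ct^{e/2}$. The set $\{|\hat P_t|<\epsilon_t\}$ lies in $B_{1/2}$ for small $t$. So Lemma 2.1 and Chebychev's inequality yield

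$$(6.4)\qquad V(P_t,\alpha)\le Ct^{e/3}\alpha^\tau,\qquad\alpha\le\epsilon_t .$$

Apply Lemma 5.3 with the exponent $\sigma_2$. If $u\ge p$, then (6.3) and (6.4) contradict (5.5). Hence $u<p\le k$, so $\alpha_t\ge\epsilon_t$, and (5.6) gives

$$\beta_t^{-\sigma_1}V(P_t,\beta_t)\le C\,t^{(k-u)(\sigma_2-\sigma_1)}\log^n(1/t)\,N_{\sigma_1}(P_t,\epsilon_t).$$

Thus (6.2) holds for small $t$, a contradiction.

*Step* 2. Fix such a $c_1$. The triples $(P,\epsilon,\beta)$ allowed in the theorem form a bounded semialgebraic set. By Lemma 3.2, it suffices to bound

$$\Phi=\frac{V(P,\beta)}{\beta^\sigma N_\sigma(P,\epsilon)}$$

along an arc in this set. Write $\epsilon_t\sim t^p$ and $\beta_t\sim t^k$, with $k\ge p$. The case $k=0$ is trivial. Otherwise apply Lemma 5.3 with the exponent $\sigma_1$. There are three cases.

*Case* 1: $k>p$. By (5.6) and (6.2),

$$\beta_t^{-\sigma_1}V(P_t,\beta_t)\le C\log^n(1/t)\,N_{\sigma_1}(P_t,\epsilon_t).$$

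Since $N_{\sigma_1}\le\epsilon_t^{\sigma-\sigma_1}N_\sigma$, we get $\Phi\le Ct^{(k-p)(\sigma_1-\sigma)}\log^n(1/t)$, which is bounded.

*Case* 2: $k=p$ and $u<k$. Then $\alpha_t\ge\epsilon_t$, and (5.6) gives $\Phi\le Ct^{(k-u)(\sigma_1-\sigma)}\log^n(1/t)$, which is bounded.

*Case* 3: $k=p=u$. Choose $K$ so large that $\alpha_t\ge\epsilon_t$. By (6.1), $\nu(P_t,\alpha_t)\le Ct^{\tau u}$. So (5.6) holds without the logarithm, and $\Phi\le C$. ∎

*Proof of the Main Theorem, part* (ii). Let $s=\delta+\kappa$. Choose $M$ and rational numbers $\sigma',\gamma$ with

$$\sigma:=s+2n/M<\sigma'<\tau',\qquad\gamma\ge\delta-\tau .$$

Let $\epsilon=cA^{-1/(\delta-\tau)}$ and $\|g-f\|\le\epsilon$. Form the polynomials $P_q$ of $g$, with $r'=1$. For $\alpha\ge\epsilon$, (3.2) gives

$$V(P_q,\alpha)\le C\,\mathrm{Vol}\{z\in B;\ |f|\le C\alpha\}\le CA\alpha^\delta\le Cc^{\delta-\tau}\alpha^\tau(\alpha/\epsilon)^\gamma .$$

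So (6.1) holds when $c$ is small. Theorem 3, applied with $\sigma'$, and Chebychev's inequality show that for $\beta\le\epsilon$

$$V(P_q,\beta)\le C\beta^{\sigma'}N_{\sigma'}(P_q,\epsilon)\le C\beta^{\sigma'}\epsilon^{\sigma-\sigma'}\int_B|\hat P_q|_\epsilon^{-\sigma}dV .$$

Integrating against $\beta^{-\sigma-1}d\beta$ over $(0,\epsilon)$, we find

$$\int_B|\hat P_q|^{-\sigma}dV\le C\int_B|\hat P_q|_\epsilon^{-\sigma}dV .$$

Now integrate in $q$ and use both inequalities in (3.3):

$$\int_{B_r}|g|^{-s}dV\le C\int_B|g|_\epsilon^{-s}dV\le C\int_B|f|_\epsilon^{-s}dV\le C\epsilon^{-\kappa}A .$$

This is (1.4) with $\theta=1+\kappa/(\delta-\tau)$. As before, (1.5) follows from (4.2). ∎

## 7. Sharpness of the estimates

Let $\tau\in\mathcal E_n$ be positive, and let $F$ be a polynomial map with $\delta_0(F)=\tau$. After a dilation and a normalization we may assume that $\|F\|\le1/2$. By [10, Proposition 1.7], we may also assume that for small $\alpha$

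$$(7.1)\qquad c\,\alpha^\tau\le\mathrm{Vol}\{z\in B_r;\ |F|<\alpha\}\le\mathrm{Vol}\{z\in B;\ |F|<\alpha\}\le C\alpha^\tau\log^{n-1}(1/\alpha).$$

Set $f_\epsilon=(F,\epsilon)$, so that $\|f_\epsilon-f_0\|=\epsilon$. By (7.1), the integrals of $|f_\epsilon|^{-s}$ over $B_r$ and over $B$

- are bounded if $s<\tau$;
- lie between $c\log(1/\epsilon)$ and $C\log^n(1/\epsilon)$ if $s=\tau$;
- lie between $c\epsilon^{\tau-s}$ and $C\epsilon^{\tau-s}\log^{n-1}(1/\epsilon)$ if $s>\tau$.

Three choices of $\tau$ give the claims made in the introduction.

(a) Take $\tau=\delta_-$ and $f=f_\epsilon$. The integral diverges at $f_0$, whose distance from $f$ is at most $C(A^{-1}\log^{n-1}A)^{1/(\delta-\delta_-)}$. So the power in (1.3) cannot be lowered, even for the linear deformation $(F,\epsilon-w)$. Taking $g=f$ shows that (1.4) requires $\theta\ge1+\kappa/(\delta-\delta_-)$.

(b) Take $\tau=\delta\in\mathcal E_n$. The integral diverges within distance $\exp(-cA^{1/n})$ of $f_\epsilon$, so no power of $A$ is an admissible radius. If (7.1) holds without the logarithm, as it does for $n=1$, this distance is at most $e^{-cA}$, which matches part (iii).

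(c) Take $\tau=\delta_+<\infty$. The integrals of $|f_0|^{-\delta}$ and $|f_\epsilon|^{-\delta}$ differ by at least $c\epsilon^{\delta_+-\delta}$. So (1.5) fails for $\kappa>\delta_+-\delta$.

*Remarks.* 1. If (1.2) holds with $\tau=\delta_-$, and in particular if $n\le2$, the logarithm in (a) can be removed. Let $P$ be the Taylor polynomial of $F$ of degree less than $M$. By subadditivity of thresholds [10, §2], $\tau\le\delta_0(\hat P)\le\tau+2n/M$. So $\delta_0(\hat P)=\tau$ for large $M$.

By (7.1) for $\hat P$, the semialgebraic function $\nu(P,\alpha)$ is of size $\alpha^\tau$. Apply Lemma 5.3 to the constant arc $P$, with $\beta_t=t$. The lower bound in (7.1) forces $u=1$, and the last assertion of the lemma gives $V(P,\alpha)\le C\alpha^\tau$. With a multiple of $\hat P$ in place of $F$, both the radius and the bound in part (ii) are attained up to constant factors.

2. For $\delta<2$, the power in (1.3) is already optimal when $J=1$. Indeed, $F$ can be taken scalar [10, Proposition 1.5]. One then replaces $f_\epsilon$ by $F+w$ for a suitable $|w|<\epsilon$, since the mean of $|F+w|^{-\delta}$ over this disk is of size $|F|_\epsilon^{-\delta}$.

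COROLLARY 7.1. *Let $0<s<s'$ and $0<r<1$. The following are equivalent:*

- *the interval $[s,s']$ contains no element of $\mathcal E_n$;*
- *for each $J$ there are $C,\theta$ such that all holomorphic $J$-vectors with $\|f\|\le1$ satisfy*

$$\int_{B_r}|f|^{-s'}dV\le C\Big(\int_B|f|^{-s}dV\Big)^\theta .$$

*For $n\le2$ the least admissible exponent is $\theta=(s'-s_-)/(s-s_-)$, where $s_-$ is the largest element of $\mathcal E_n$ below $s$.*

*Proof.* The first condition implies the second by (1.4) with $g=f$. If $\tau\in[s,s']\cap\mathcal E_n$, the maps $f_\epsilon$ violate the inequality as $\epsilon\to0$. The last assertion follows from part (ii) of the Main Theorem and from (a). ∎
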